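# Universal branching submanifolds of spheres exist exactly up to dimension seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $4\le n\le 7$ we construct a closed smooth submanifold $F\subset S^n$ of codimension two such that every closed connected oriented smooth $n$-manifold is a covering of $S^n$ branched over $F$. No such submanifold exists for $n\ge 8$.

## Introduction

Alexander [A] proved in 1920 that every closed oriented triangulated $n$-manifold covers $S^n$ with branching over the codimension two skeleton of an $n$-simplex. One branching set thus serves for all manifolds of a given dimension, but it is singular when $n\ge3$. In dimension three, Hilden, Hirsch and Montesinos replaced it by a knot depending on the manifold. Thurston [T] then obtained smoothness and universality together by constructing a universal link, and universal knots followed [HLM].

In dimension four, Iori and Piergallini [IP] showed that each closed oriented manifold has some non-singular branching surface. Piergallini and Zuddas [PZ] raised the problem of finding one surface in $S^4$ that works for all of them, and solved the analogous problem for 2-handlebodies over $B^4$. Later work on universal branching sets has treated contact 3-manifolds [CE] and other three-dimensional bases [GGRR]. In high dimensions, Berstein and Edmonds [BE] and Brand [B] found obstructions to smooth branching.

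Call a closed smooth submanifold $F\subset S^n$ of codimension two *universal* if every closed connected oriented smooth $n$-manifold is a covering of $S^n$ branched over $F$. We determine when such a submanifold exists.

**Theorem.** *Let $n\ge2$. The sphere $S^n$ contains a universal submanifold if and only if $n\le7$. For $4\le n\le7$, the coverings can be chosen with all local degrees at most three.*

The cases $n=2$ (three points) and $n=3$ are classical. The failure for $n\ge8$ goes back to [BE], and we include a short proof. Our contribution is the existence statement, whose main part concerns $n=5,6,7$. The proof does not presuppose that the individual manifolds admit smooth branching sets.

Everything below is smooth. A map $p:X\to W$ of $n$-manifolds, with $X$ compact, is a *branched immersion* if it is locally of the form $(z,x)\mapsto(z^e,x)$, with $z\in\mathbb C$, and $e=1$ near $\partial X$. The integer $e$ is the *local degree*. The points with $e>1$ form the *singular set*, and its image is the *branching set*. If $X$ is closed and the branching set lies in a submanifold $F$, then $p$ is a *covering branched over $F$*. We allow $F$ to be disconnected and non-orientable. Section 6 shows that one may also require all of $F$ to be branched.

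For a plane bundle $\nu$, let $\nu^e$ be the plane bundle that receives the fibrewise power map $z\mapsto z^e$. Its twisted Euler class is $e$ times that of $\nu$. All our branched immersions are given near the singular set by such power maps. A *framing* always means a stable trivialization.

We do not use symmetrization. Section 1 shows how to separate finitely many branching sets without changing the covering manifolds. Section 2 shows that a covering can be completed from a neighbourhood of part of its singular set by using pieces from a finite list. Section 3 arranges that this part covers a fixed manifold, and Section 4 solves the remaining homotopy problem. The theorem is proved in Section 5.

Several ideas have predecessors. Crossings are paired along arcs in [IP], and bands are cut by means of extra branching components in [PZ]. Wrinkles come from [EM], and finite lists of local models appear in [CT] and [CMP]. Section 3 is an embedded relative of the domination theorems of [G] and [LS]. The bundle-theoretic description of branching follows [B].

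## 1. Moves that remove crossings

**Tubing.** Let $X\to P$ be a branched covering of a ball of dimension $m\ge4$, with smooth branching set $A$. Take two small balls $Q_\pm$ centred on $A$. Suppose that over each there is just one branched component, of degree $d$. We call its sheets *active*.

Join the balls by an arc $\gamma$ missing $A$, and let $Q$ be their union with a thin neighbourhood of $\gamma$. Write $Q=B\times[-1,1]$ so that $A\cap\partial Q=L\times\{\pm1\}$, where $L$ is an unknotted sphere in the ball $B$. Suppose that the covering of $\partial Q$ extends to a product covering of $B\times[-1,1]$ branched over $L\times[-1,1]$. Substituting this product for the covering over $Q$ is called *tubing along $\gamma$*. Its effect is the following.

**(T)** *Tubing is surgery on the $d-1$ circles formed by one chosen active lift of $\gamma$ together with each of the others. The belt spheres are the lifts of $S=\partial B\times\{0\}$ to the corresponding $d-1$ sheets.*

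Indeed, the active part of the covering of $B$ is a disc $E$ minus $d-1$ discs $E_i$. Before tubing, the active part over $Q$ consists of two balls joined by $d$ one-handles. This is $E\times[-1,1]$ with $d-1$ one-handles attached along the $E_i\times\{\pm1\}$. Surgery on the circles running over these handles gives $(E-\bigcup E_i)\times[-1,1]$.

**Lemma 1.** *Let $P=(D^2)^j$, with $j\ge2$ and coordinates $w_1,\dots,w_j$. For each $c$, let $f_c:D^2\to D^2$ be a branched covering with at least two critical values, each the image of just one critical point. Assume that $f_1$ has exactly two critical values $\pm a\in\mathbb R$, of equal local degree. Let $X_c\to P$ be the pullback of $f_c$ by $w_c$, with branching set $A_c$.*

*These coverings can be changed over the interior of $P$ so that:*

1. *each $X_c$ is unchanged up to a diffeomorphism fixing its boundary;*
2. *the new branching sets are mutually transverse submanifolds, with no point common to all $j$;*
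3. *each singular set is still embedded by its covering map, and no new local degrees occur.*

*Co-orientations of the $A_c$ extend to the new branching sets, provided those of the two components of $A_1$ are opposite.*

*Proof.* Put $m=2j$.

*Step 1: removing the common points.* The points of $\bigcap A_c$ come in pairs exchanged by the reflection $\rho(w)=(-\bar w_1,w_2,\dots,w_j)$. For each pair take small balls $Q_+$ and $Q_-=\rho(Q_+)$ about them. Join a point $y\in\partial Q_+$ to $\rho(y)$ by an arc $\gamma$ missing all the $A_c$. Choose the product structure on $Q$ so that its ends are identified by $\rho$.

For each $c$, the reflection lifts to an isomorphism between the active parts over $Q_\pm$. Tubing is possible if transport along $\gamma$ agrees with this lift. Now $\pi_1(P-\bigcup A_c)$ is the product of the fundamental groups of $j$ punctured discs. Take $\gamma$ trivial in the factors $c>1$.

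The monodromy group of $f_1$ is generated by two $d$-cycles with one common letter. For $d=2$ it is the symmetric group on three letters. For $d\ge3$ it contains the alternating group on $2d-1$ letters, because the commutator of the generators is a 3-cycle whose conjugates link all the letters. In both cases it is $d$-transitive, so the first factor of $\gamma$ can be chosen as required.

Tube all the coverings along these arcs, taken disjoint. Inside $Q$ the branching sets become $(A_c\cap\partial Q_+)\times[-1,1]$. They have no common point. Since $\rho$ preserves the stated co-orientations, these extend.

*Step 2: undoing the surgeries.* Fix $Q$ and $c$, and let $d$ now be the number of active sheets of $X_c$. Inside a slightly larger ball $Q^+$, choose a thin neighbourhood $S\times D^2$ of a parallel copy of $S$. It misses all the branching sets, and we use disjoint copies for different $c$. Let $S'$ and $S''$ be two of the spheres $S\times\{\mathrm{pt}\}$ in its interior.

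Draw an arc $\beta$ from $S'$ directly out of $S\times D^2$ and $Q^+$. Thereafter it stays outside all the enlarged balls and misses all the branching sets, until it ends on the component of $A_c$ through $Q_+$.

By Riemann–Hurwitz, the monodromy cycles of $f_c$ form a tree. Hence some other cycle shares exactly one letter with the cycle of this component. Let $\beta$ go once around the corresponding component of $A_c$. The $d$ sheets branched at the end of $\beta$ are then transported back to $d-1$ active sheets and one inactive sheet.

Join these $d$ sheets over $S\times D^2$ by branching along $S'$ and $S''$, using the transported cycle and its inverse. Thus $d$ copies of $S\times D^2$ are replaced by $S\times\Pi$, where $\Pi$ is a sphere with $d$ holes.

Let $K$ be the union of $S\times\Pi$ with the rest of the inactive lift of $Q^+$. Since $S$ is unknotted in that ball, $K$ is a ball minus $d-1$ parallel unknotted copies of $S\times D^2$. It is therefore the connected sum of a ball and $d-1$ copies of $D^{m-1}\times S^1$.

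Gluing these last copies separately into the active sheets would perform surgery on the belt spheres in (T), and so would restore the original $X_c$. Our manifold is consequently the connected sum of $X_c$ with $d-1$ copies of $S^1\times S^{m-1}$ for each $Q$. More precisely, each $Q$ contributes a sphere with $d$ holes, attached to $X_c$ minus $d$ balls.

*Step 3: deleting the summands.* Tube the $c$-th covering along each of its arcs $\beta$. This is allowed by the choice of the cycle, and we co-orient $S'$ to match. The $d$ active lifts of $\beta$ start at one point of $K$ and leave $K$ through its $d$ different boundary components. Afterwards they run in the simply connected part coming from $X_c$.

The circles in (T) are therefore homotopic to the circle factors of the summands $S^1\times S^{m-1}$. Since $m\ge4$, they are isotopic to them. Surgery on these circles, with any framing, deletes the summands. Steps 2 and 3 create no intersections between different branching sets. ∎

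The new branching sets depend only on the chosen arcs. In particular, let $j=2$, and let the monodromies of $f_2$ be $(1\,2\dots e)$ and two fixed transpositions generating the symmetric group on $\{e,e+1,e+2\}$. Then the same sets serve for every $e\ge2$.

Now fix a closed submanifold $N\subset S^n$ of codimension two, with normal bundle $\mu$ and a tubular neighbourhood. Let $\pi:R\to N$ be a finite covering of some components of $N$. Let $\nu$ be a plane bundle on $R$ with $\nu^e\cong\pi^*\mu$, where $e\in\{2,3\}$ is locally constant. The power map then defines a branched immersion of the disc bundle of $\nu$ into $S^n$. We call it *standard over $N$*.

**Proposition 2.** *Let $4\le n\le7$. Given $N$, there is an $\varepsilon>0$ with the following property. Let $p_c:D^n\to S^n$ be finitely many branched immersions. Suppose that each has local degree 9 along its singular set, and embeds that set as an orientable submanifold $C_c$ of diameter less than $\varepsilon$.*

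*Then there is a closed submanifold $F\subset S^n$ such that every $p_c$, and every map standard over $N$, can be changed away from the boundary into a branched immersion of the same manifold with branching set in $F$ and local degrees at most three.*

*Proof.* We begin with a way of splitting branching sets. A closed orientable submanifold of codimension two in a ball has trivial normal bundle. So if $p_c$ has local degree $2d-1$, then near its singular set it is the pullback of $z\mapsto z^{2d-1}$ by a normal coordinate $w_c$ along $C_c$. Replace this map, near zero, by one with two critical points of local degree $d$ and critical values $\pm a$. This replaces $C_c$ by two parallel copies, which we co-orient oppositely.

Put the $C_c$ in general position, and suppose that at most $j$ pass through any point. Let $\Delta$ be a component of an intersection of $j$ of them. The corresponding functions $w_c$ identify a neighbourhood of $\Delta$ with $\Delta\times(D^2)^j$. Split all the $C_c$, with $a$ very small, and apply the product of $\Delta$ with Lemma 1 in each such neighbourhood. The domains are unchanged, the branching sets remain orientable, and at most $j-1$ now pass through any point.

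Since $n\le7$, we can start with $j=3$. Two rounds make the $C_c$ disjoint and lower the local degree from 9 to 5 and then to 3. They take place arbitrarily near the original sets. Make the resulting $C_c$ transverse to $N$.

To treat $N$ we supply it with spare sheets. Cover $N$ by small discs $U_i$ carrying unit normal fields $\sigma_i$ that are pairwise distinct on overlaps. This is possible because balls of small radius can be chosen with bounded overlap. On such balls the holonomy of $\mu$ is negligible, so nearly parallel fields with distinct angles can be chosen one at a time. Choose $\varepsilon$ so that each $\Delta_c=C_c\cap N$ lies well inside some $U_{i(c)}$.

For small $r$, consider the disjoint $(n-1)$-discs
$$\{t\sigma_i(x):x\in U_i,\ r\le t\le2r\},$$
with rounded corners. Let $O_i$ be their boundaries, taken transverse to the $C_c$. Given a standard map, choose a lift of the $i$-th disc for each lift of $U_i$ to $R$. Cut along it and insert two copies of $S^n$ cyclically, with local degree 3 over $O_i$. This changes the domain only by connected sums with spheres.

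Split all the $C_c$ and $O_i$ into pairs of local degree 2. Near $\Delta_c$, use as first coordinate $w_c$. As second coordinate use the normal coordinate of $N$, restricted to a disc $\Omega$ that contains $0$ and $r\sigma_{i(c)}$ and meets no other part of any $O_i$. For small $r$ this gives a neighbourhood $\Delta_c\times D^2\times\Omega$. Over $\Omega$, each branched component of a modified standard map has the monodromy described after Lemma 1. Apply that lemma, with the same branching sets for all these components.

Every other crossing is between a split $O_i$ and a split $C_c$, and Lemma 1 removes it directly. Let $F$ be the union of the resulting disjoint branching sets. ∎

## 2. Presentations by finitely many pieces

A *formal immersion* between $m$-manifolds $X$ and $W$ is a map $f$ together with an isomorphism $\Phi:TX\to f^*TW$. It is *genuine* where $\Phi=df$. A *tile* is a formal immersion of $D^m$ that is genuine outside the concentric ball of half the radius.

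We use the Smale–Hirsch theorem [H] in its relative and parametric forms. It deforms formal immersions to genuine ones in positive codimension. In codimension zero it does so when only handles of index less than $m$ are added to the region that is already genuine.

**Lemma 3.** *Fix a closed manifold $W$ and a closed co-oriented hypersurface in it, possibly empty. There is a finite list of tiles with the following property. Let $X$ be compact, with a formal immersion into $W$ that is genuine near $\partial X$ and maps $\partial X$ as a covering of components of the hypersurface. Then it is homotopic, relative to $\partial X$, to one that is genuine outside finitely many disjoint balls and equals a listed tile on each ball.*

*Proof.* Call $(f,\Phi)$ *good* at a point if the segment from $df$ to $\Phi$ consists of isomorphisms there. This condition is open, and on a good region we can homotope $\Phi$ to $df$. The words "bounded" and "uniform" will refer to constants independent of $X$.

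We may assume that an initial collar of $\partial X$ covers a fixed collar in $W$. After it, insert a long collar on which the data do not depend on the collar coordinate. Multiply $\Phi$ by a function rising slowly along this second collar from 1 to a large constant. Give $X$ the metric pulled back by $\Phi$.

After a fixed rescaling of $W$, and with the constant large enough, $X$ has bounded geometry and normal charts of radius 10 centred outside the initial collar. In these charts $f$ is bounded in $C^2$, and $\Phi^{\pm1}$ is bounded in $C^1$. Choose a maximal 1-separated set of centres. Colour it with a bounded number of colours so that charts of the same colour are disjoint.

We treat one colour at a time and maintain the following situation.

- The data are bounded as above.
- There is a closed set $G$ containing the initial collar and the unit balls about the centres already treated.
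- The set $G$ contains disjoint marked balls, each taken from a finite list of round balls in a chart.
- The data are uniformly good on a uniform neighbourhood of $G$, except in the concentric quarter-radius balls of the marked balls.

In a chart of the next colour, the triples $(f,\Phi,G)$ range over a precompact set for the $C^1$, $C^0$ and Hausdorff topologies. Take a triple in its closure. Enlarge $G$ slightly, within its good neighbourhood, to a submanifold $G'$ of codimension zero. Mark a small ball in each component of the radius-two ball minus $G'$.

Smale–Hirsch gives a homotopy, fixed on $G'$ and outside radius three, that makes the data good on the radius-two ball except in $G'$ and the new quarter-radius balls. The same homotopy serves for all nearby triples, after a small interpolation supported away from $G$. Finitely many such choices suffice by compactness. Thus the bounds persist when we add the unit ball and the new marked balls to $G$.

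At the end $G=X$. The restrictions to the marked balls form a precompact family that is uniformly good outside quarter radius. One more small interpolation makes them agree, on the balls of three-quarter radius, with members of a finite list. Finally homotope $\Phi$ to $df$ on the good region. ∎

Consider the map $\omega:D^{m-1}\times[0,1]\to\mathbb R^m$ given by
$$\omega(x,s)=\bigl(x,\ s-\chi(s)b(|x|)\bigr).$$
Here $\chi$ rises from 0 to 1 and is constant near the endpoints. The function $b$ is non-increasing, is a constant greater than 1 on $[0,1/2]$, vanishes near 1, and has 1 as a regular value.

A *wrinkle* is $\omega$ followed by an embedding of a ball containing its image. We call the embedded ball its *box*. Its formal derivative is obtained by replacing the last diagonal entry of $d\omega$ by 1.

**Lemma 4.** *Every tile is homotopic, relative to its outer shell, to a formal immersion that is genuine outside finitely many disjoint wrinkles. Their boxes may be taken arbitrarily small.*

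*Proof.* Make the tile an embedding near its centre. On the remaining annulus it is a path of formal co-oriented immersions of $S^{m-1}$. By Smale–Hirsch, this path can be taken to be a regular homotopy.

Let $E(x,t)$ be the normal exponential map of one of these hypersurfaces. Choose small discs $D_1,\dots,D_k$ in $S^{m-1}$ whose half-radius discs cover it. Transfer to them a function $b$ with $b(0)=2k+2$, obtaining functions $b_i$. For $0\le s\le2k+1$ and small $\delta>0$, put
$$h(x,s)=\delta\Bigl(s-\sum_i\chi(s-2i+1)b_i(x)\Bigr),$$
with $\chi$ extended by constants.

The map $E(x,h(x,s))$ is a wrinkle on each $D_i\times[2i-1,2i]$, after a shear of the target, and is an immersion elsewhere. It ends at normal height at most $-\delta$. From there an immersed collar reaches any sufficiently close hypersurface of the regular homotopy.

Finitely many such steps traverse the regular homotopy. Shrinking the normal heights identifies the resulting formal immersion, up to homotopy, with the original path. ∎

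**Lemma 5.** *For every $d\ge2$ there is an $O(m-1)$-equivariant branched immersion $\omega_d:D^{m-1}\times[0,1]\to\mathbb R^m\cup\{\infty\}$ that equals $\omega$ near the boundary. Its singular set has local degree $d$ and is embedded onto a round $(m-2)$-sphere in the box.*

*Proof.* The orbit space of $S^m$ is the half-plane $\{r\ge0\}$ together with infinity. This is a disc. The boundary of the domain maps to the arc made of the segment $t=0$, the segment $r=1$ and the graph $t=1-b(r)$. The arc has exactly one loop.

Take the $d$-fold cyclic covering of the disc branched at a point inside this loop. The arc lifts to an embedded arc. On its inner side it cuts off a disc containing the singular point. Identify that disc with the orbit rectangle of $D^{m-1}\times[0,1]$, extending the lift of $\omega$ near the three boundary sides and respecting collars of the axis. Rotating gives $\omega_d$. ∎

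We next describe the information from which a covering will be built. Let $A$ be a space with a plane bundle $\mu$. A *datum on $M$ over $A$* consists of:

- a closed submanifold $R\subset M$ of codimension two, with normal bundle $\nu$ and a locally constant function $e:R\to\{2,3\}$;
- a map $f:R\to A$ and an isomorphism $\nu^e\cong f^*\mu$;
- a framing $\varphi$ of $TR\oplus\nu^e$, and a framing $\psi$ of $M-R$ that near $R$ is pulled back from $\varphi$ by the power map.

Suppose that $A=N\subset S^n$ and that $\mu$ is its normal bundle. Then $TN\oplus\mu$ is framed, so $\varphi$ amounts to a stable isomorphism $TR\cong f^*TN$. Call the datum *integrable* if $f$ is a covering of some components of $N$ and this isomorphism is homotopic to $df$.

**Proposition 6.** *Let $4\le n\le7$. For every closed $N\subset S^n$ of codimension two there is a closed submanifold $F\subset S^n$ with the following property. Every closed connected $n$-manifold having an integrable datum over $N$ is a covering of $S^n$ branched over $F$, with local degrees at most three.*

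*Proof.* Apply Lemma 3 to $S^n$ and the boundary of the tubular neighbourhood of $N$. Apply Lemma 4 to the finitely many tiles, with boxes smaller than the $\varepsilon$ of Proposition 2. Replace each wrinkle by $\omega_9$, extending its box to a diffeomorphism of $S^n$ by the disc theorem. Proposition 2, applied to this finite family, gives $F$.

An integrable datum on $M$ defines a standard map on a neighbourhood $V$ of $R$. The framing induced by this map extends over $X=M-\operatorname{Int}V$. Since $SO(n+1)\to SO$ is $n$-connected, the extension can be represented, relative to the boundary, by an isomorphism $TX\oplus\mathbb R\cong\mathbb R^{n+1}$. The image of the last vector and its orthogonal complement define a formal immersion $X\to S^n$.

Apply Lemma 3, and insert the fixed wrinkled versions of the tiles. Then replace the wrinkles and the map on $V$ by the branched immersions of Proposition 2. The result is a branched immersion $M\to S^n$ with branching set in $F$. ∎

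## 3. Making a datum integrable

We need one elementary modification of data.

**(H)** *Suppose that $\nu$ is trivialized over a compact domain $U\subset R$, so that $U\times\mathbb C\subset M$. Replace $U$ by a hypersurface $U'\subset U\times\mathbb R$ that agrees with it near the boundary and separates the two ends. The datum passes to the new submanifold. The map $f$, the bundle $\nu$ and the framing $\varphi$ are pulled back by $U'\to U$, using $TU'\oplus\mathbb R=T(U\times\mathbb R)|_{U'}$.*

To see this, extend $\varphi$ to a framing $\psi_1$ of $U\times\mathbb C$. Up to homotopy we have $\psi=\psi_1\cdot z^{e-1}$, where non-zero complex numbers act on a stabilizing plane. Choose a defining function $t$ for $U'$, equal to $\operatorname{Re}z$ away from the modification. The required framing is
$$\psi'=\psi_1\cdot(t+i\operatorname{Im}z)^{e-1}.$$
The same formula, applied to two parallel discs, joins two components with the same $e$ by a tube.

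**Proposition 7.** *Let $n\in\{5,6,7\}$, and let $N_0\subset S^n$ be closed, connected and of codimension two. Suppose that, for $e=2$ and for $e=3$, the sphere $S^n$ has an integrable datum over $N_0$ whose submanifold $N_e$ is non-empty and connected, with local degree $e$.*

*Then there is a closed $N\subset S^n$ such that every closed $n$-manifold with a datum over $N_0$ has an integrable datum over $N$.*

*Proof.* Put $m=n-2$. Apply Lemmas 3 and 4 to $W=N_0$. We obtain a fixed finite list of tiles with very small wrinkles. Let $C_1,\dots,C_k\subset N_0$ be the branching spheres of the corresponding maps $\omega_3$, in general position. Now take any datum $(R,f,\dots)$ on $M$.

*Step 1: a formal immersion.* Represent the stable isomorphism by
$$TR\oplus\mathbb R\cong f^*TN_0\oplus\mathbb R.$$
On each component of $R$, the obstruction to removing the trivial summand is the degree of the last vector, relative to the constant section. Adding a trivial 1-handle or 2-handle by (H) changes this degree by that of the relative Gauss map. These two changes are $-1$ and $+1$. We may therefore make the obstruction vanish.

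We now have a formal immersion $R\to N_0$. Homotope it so that its only non-genuine parts are the listed wrinkles inside the listed tiles.

*Step 2: a branched map.* Replace each wrinkle by $\omega_3$, regarding its box as a ball in $S^m$. The preimage of the complement of the box is a union of balls, each mapped diffeomorphically. Replace each of these by $N_e$ minus a lift of the box, where $e$ is the local degree assigned to that component of $R$. This gives a branched immersion
$$q:R_1\to N_0,$$
where $R_1$ is a connected sum of $R$ with copies of the $N_e$.

Realize the connected sum in $M$. To do so, insert the given data on $S^n$ into small balls of $M-R$, and join them to $R$ by tubes. We obtain a datum with submanifold $R_1$ and map $q$.

Extend $dq$ stably across the singular set by a fixed null-homotopy of the loop $z^2$ in $SO(3)$. We claim that the stable isomorphism of the datum is homotopic to this extension. The two agree on the punctured summands. Their only possible discrepancy is thus an element of $\pi_m(SO)$ for each wrinkle and its tubes.

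This group is zero for $m=4,5$. For $m=3$ it is $\mathbb Z$, and the discrepancy is measured by a relative Pontryagin number. The local construction is symmetric under a reflection of $D^{m-1}$, so that number equals its negative and vanishes.

We also need $\nu$ to be trivial near each $q^{-1}(C_i)$. There is a fixed $\rho>0$ such that the image of every path crossing the outer shell of a tile has diameter at least $\rho$. Take the boxes much smaller than $\rho$ and than the injectivity radius of $N_0$.

A component of the preimage of a box is then either a ball mapped diffeomorphically, or lies in a single modified tile. In the second case it meets each added $N_e$ only in a small ball about the point of attachment. In both cases $\nu$ is trivial on it.

*Step 3: removing the branching.* Let $T\subset D^2\times\mathbb R$ be an unknotted punctured torus, agreeing with $D^2$ near the boundary. Let $\alpha,\beta$ be its standard curves, meeting once. Both have value zero under the quadratic form of the induced spin structure.

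The assignment $\alpha\mapsto(1\,2)$, $\beta\mapsto(2\,3)$ defines a threefold covering $\widetilde T\to T$. Its total space has genus two and one boundary component. The degree-one lifts of $\alpha$ and $\beta$ are disjoint and homologically independent. They span a Lagrangian on which the pulled-back quadratic form vanishes, so its Arf invariant is zero.

Spin structures on $\widetilde T$ are classified up to diffeomorphism by the Arf invariant. We may therefore embed $\widetilde T$ in $D^2\times\mathbb R$, standardly near the boundary, so that it inherits the pulled-back spin structure. Since $\pi_2(SO)=0$, its stable framing is then the pulled-back framing, relative to the boundary.

Choose a neighbourhood $C_1\times D^2$ in which the normal coordinates of the other $C_i$ are constant along the discs. Its preimage consists of:

- pieces $C_1\times D^2$, mapped by $\mathrm{id}\times z^3$;
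- pieces $\widetilde C\times D^2$, mapped by $q|_{\widetilde C}\times\mathrm{id}$.

In $N_0$, replace $C_1\times D^2$ by $C_1\times T$, using a trivialization of its normal bundle. In $R_1$, use (H) to replace the discs by $\widetilde T$ in the first case and by $T$ in the second.

The new map is unbranched on these pieces except over the remaining $C_i$. In each $C_i$, the piece $(C_i\cap C_1)\times D^2$ has become $(C_i\cap C_1)\times T$. By (H) and the choice of $\widetilde T$, the stable isomorphism of the datum is still the derivative of the new map. The normal bundles are pulled back from the old ones, so they remain trivial along the remaining $C_i$ and their preimages.

Repeat for $C_2,\dots,C_k$. The final target $N\subset S^n$ depends only on the fixed list, and the final datum over it is integrable. ∎

## 4. Data in dimensions at most seven

On the Thom space of a plane bundle $\nu$, multiplication by $z^{e-1}$ defines a stable difference bundle $\delta_e=\nu-\nu^e$. If $U$ is the twisted Thom class, then
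$$w_2(\delta_e)=(e-1)U,\qquad p_1(\delta_e)=(1-e^2)U^2,$$
the second equality holding rationally. A submanifold $R\subset M$ with local degrees determines a stable bundle $\delta(R)$ by collapse. The framings in a datum exist precisely when $TM=\delta(R)$ stably.

For $(A,\mu)$, let $A_e\to A$ be the fibration of $e$-th roots of $\mu$. It is pulled back from the power map $BO(2)\to BO(2)$ and has fibre $B\mathbb Z/e$. Let $\mathcal T_e(A)$ be the Thom space of its tautological root. By transversality, a datum over $A$ is provided by any map
$$M\to\mathcal T_2(A)\vee\mathcal T_3(A)$$
that pulls $\delta_2\vee\delta_3$ back to $TM$.

Recall that $\mathbb{CP}^2/\mathrm{conj}=S^4$ [Ku]. The branching surface is an $\mathbb{RP}^2$ whose normal bundle $\mu_0$ has Euler number $\pm2$.

**Proposition 8.** *Every closed oriented manifold of dimension at most seven has a datum over $(\mathbb{RP}^2,\mu_0)$.*

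*Proof.* By taking a product with a torus and then restricting, we may assume that $M$ is connected of dimension seven.

*Step 1: two classifying spaces.* Let
$$\mathcal P=\mathbb{CP}^2\times_{\mathbb Z/2}S^\infty,$$
with the conjugation action. The normal bundle of $\mathbb{RP}^2\times\mathbb{RP}^\infty\subset\mathcal P$ is a square root of $\mu_0$. Let $\mathcal T$ be its Thom space, which maps to $\mathcal T_2(\mathbb{RP}^2)$.

The complement of $\mathbb{RP}^2$ in $\mathbb{CP}^2$ retracts equivariantly onto the conic $\sum z_i^2=0$. The quotient $C$ of this conic is the Grassmannian of planes in $\mathbb R^3$. Hence $\mathcal T\simeq\mathcal P/C$.

If $L$ is the universal plane bundle, then $\mathcal P$ is the sphere bundle of $3L$ over $BO(2)$. The bundle $L$ restricts to the tautological one on $C$. Put
$$\mathcal T^+=BO(2)/C.$$
Thus $\mathcal T^+/\mathcal T$ is the Thom space of $3L$.

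Stable bundles on $\mathcal T$ and $\mathcal T^+$ are determined by their pullbacks to $\mathcal P$ and $BO(2)$. Indeed, the generator of $[C,SO]=\mathbb Z/2$ extends over $BO(2)$.

The derivative of $\mathcal P\to S^4$ shows that $\delta_2$ pulls back to the tangent bundle along the fibres of $\mathcal P$. By the Euler sequence, this is stably $3L-\det L$. Consequently $\delta_2$ extends to $\mathcal T^+$ as
$$\delta^+=3\xi-\zeta.$$
Here $\xi$ is induced by $L\oplus\det L$, which is trivialized on $C$. The class $\zeta$ is induced from $\mathbb{RP}^\infty/\mathbb{RP}^2$ by $4\det L$.

**Claim.** *If $g:M\to\mathcal T^+$ and $g^*\delta^+$ is stably represented by a bundle of rank five, then $g$ compresses into $\mathcal T$.*

The tangent bundle along the fibres has rank four and is trivial on $C$. We therefore have a homotopy commutative square
$$\begin{matrix}\mathcal T&\longrightarrow&\mathcal T^+\\ \downarrow&&\downarrow\\ BSO(5)&\longrightarrow&BSO.\end{matrix}$$
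All four spaces are simply connected. The top map is 5-connected. The left map is 3-connected, since it is an isomorphism on $\pi_2=\mathbb Z/2$ and $\pi_3BSO(5)=0$.

Put $a=w_1(L)$ and $b=w_2(L)$. Then $H^*(\mathcal T^+,\mathcal T;\mathbb Z/2)$ is the ideal $(b^3)\subset\mathbb Z/2[a,b]$, and
$$w(3L-\det L)=(1+a)^2+b(1+a)+b^2+\frac{b^3}{1+a}.$$
Through degree eight, the classes $w_6,w_7,w_8,w_2w_6$ form a basis of $H^*(BSO,BSO(5);\mathbb Z/2)$. Their images are
$$b^3,\quad ab^3,\quad a^2b^3,\quad(a^2+b)b^3,$$
which form a basis of $(b^3)$ in the same range.

With coefficients in a field of any other characteristic, the upper pair has no homology through degree seven and the lower pair has none through degree eight. The map from the homotopy pushout to $BSO$ is therefore 8-connected. By Blakers–Massey, the map from $\mathcal T$ to the homotopy pullback has connectivity at least
$$\min(5+3-1,\ 8-1)=7.$$
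This proves the claim.

*Step 2: room for local degree three.* There is an integer $k$ such that, for every $g:M\to\mathcal T$ and $v\in H^4(M;\mathbb Z)$, the pair $(g,2^kv)$ lifts through
$$\mathcal T\vee S^4\longrightarrow\mathcal T\times K(\mathbb Z,4).$$

Indeed, the fibre of $S^4\to K(\mathbb Z,4)$ is 4-connected. Its groups $\pi_5=\pi_6=\mathbb Z/2$ are killed by the degree-two map of $S^4$.

The fibre of $\mathcal T\vee S^4\to\mathcal T\times S^4$ is the join $\Omega\mathcal T*\Omega S^4$. In the relevant range it agrees with the 4-connected space $\Sigma^4\Omega\mathcal T$. Its groups $\pi_5,\pi_6$ are stable. They are finite 2-groups, because $\mathcal T$ is 3-connected away from 2, and the degree-two map multiplies them by 2. Naturality now kills the obstructions in dimensions six and seven successively.

Since $BSpin\to K(\mathbb Z,4)$ is 8-connected, every $u\in H^4(M;\mathbb Z)$ determines a stable spin bundle $[u]$ with spin characteristic class $p_1/2=u$. This correspondence is additive, and $w_4[u]=u\bmod2$.

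Give the standard $\mathbb{RP}^2\subset S^4$ local degree three. The cube of its normal bundle is the pullback of $\mu_0$ by a self-map of $\mathbb{RP}^2$ of twisted degree three. We obtain a map $S^4\to\mathcal T_3(\mathbb{RP}^2)$. The pullback of $\delta_3$ has $p_1=\pm16$, so it is eight times a generator.

It is now enough to find $g:M\to\mathcal T$ and $v$ such that
$$TM=g^*\delta_2+[2^{k+3}v].\tag{1}$$

*Step 3: a four-plane bundle.* Dupont [D] proved that every closed oriented manifold of dimension congruent to 3 modulo 4 has three everywhere independent vector fields. Hence there is an oriented four-plane bundle $\eta_0$ stably equal to $TM$. If $M$ is spin, take instead the trivial four-plane bundle. The Wu class $v_4(M)=w_4+w_2^2$ vanishes, so in both cases
$$w_2(\eta_0)=w_2(M),\qquad w_4(\eta_0)=w_4(M)=w_2(M)^2.$$

We can modify any oriented four-plane bundle $\eta$ with $w_2(\eta)=w_2(M)$ as follows. Represent a given class in $H^4(M;\mathbb Z)$ by an embedded oriented 3-manifold $Z$, with normal bundle $V$. Since $Z$ is spin, $V$ and $\eta|_Z$ have the same $w_2$ and are isomorphic.

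Replace $\eta$ near $Z$ by $\mathbb R\oplus\Lambda^\pm V$. On the sphere bundle of $V$, glue at $x$ by
$$(t,J)\longmapsto tx+Jx.$$
On a normal sphere these two clutchings are left and right quaternionic multiplication. Each generates $\pi_3(SO)$. Under $\Lambda^+$, one becomes a generator of $\pi_3SO(3)$ and the other becomes trivial.

Thus, for any $u$, we can add $[u]$ to $\eta$ while adding either $[2u]$ or zero to $\Lambda^+\eta$. In particular, every stable oriented bundle with second Stiefel–Whitney class $w_2(M)$ has a representative of rank four.

The bundle $TM-3\Lambda^+\eta_0$ has $w_2=w_4=0$. It is therefore $[\kappa]$ with $\kappa$ even. Write
$$\kappa=6u+2^{k+3}v.$$
Apply both kinds of modification with this $u$. The resulting $\eta$ satisfies
$$w_4(\eta)=w_2(\eta)^2,\qquad TM=3\Lambda^+\eta+[2^{k+3}v].\tag{2}$$

*Step 4: three sections.* We show that there is a homomorphism $A:\mathbb R^3\to\eta$ of rank at least two everywhere. The rank-one condition has codimension six. If $M$ is spin, the normal bundles used in Step 3 are trivial. We can then take $\eta$ to be pulled back from $S^4\vee S^4$, where general position gives $A$.

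Suppose that $M$ is not spin. Let $\Xi$ be the rank-one locus in the sphere bundle of $\operatorname{Hom}(\mathbb R^3,\eta)$. It is an $S^3$-bundle over $M\times\mathbb{RP}^2$. If $\lambda$ is the tautological line, its normal bundle is $\operatorname{Hom}(\lambda^\perp,\eta/\lambda)$.

A generic section meets $\Xi$ in a closed 1-manifold. By the disjunction theorem of Hatcher and Quinn [HQ], whose range condition here is $7\le2\cdot6-3$, the intersection can be removed if its normal bordism class vanishes. That class lies in $\Omega_1(\Xi;\theta)$, where
$$\theta=\operatorname{Hom}(\lambda^\perp,\eta/\lambda)-TM.$$
The standard exact sequence for this group [Ko] is
$$H_2(\Xi;\mathbb Z^w)\xrightarrow{\,w_2(\theta)\,}\mathbb Z/2\longrightarrow\Omega_1(\Xi;\theta)\longrightarrow H_1(\Xi;\mathbb Z^w)\longrightarrow0,$$
with $w=w_1(\theta)=w_1(\lambda)$.

The first arrow is onto. Choose a surface mapping to $M$ on which $w_2(M)$ is non-zero. Adding a crosscap if necessary, make its Euler characteristic even. Its orientation character is then induced by a map to $\mathbb{RP}^1$, and the pair of maps lifts to $\Xi$. On this surface,
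$$\operatorname{Hom}(\lambda^\perp,\eta/\lambda)=\lambda\otimes\eta+\eta-1-\lambda$$
has $w_2=0$. Hence $w_2(\theta)$ is non-zero there.

By Künneth, $H_1(\Xi;\mathbb Z^w)=H_1(M;\mathbb Z/2)$. By the Thom–Porteous formula, the intersection is dual to $w_3(\eta)^2+w_2(\eta)w_4(\eta)$. Applying $Sq^2$ to the first equality in (2) shows that this class is zero. Thus $A$ exists.

*Step 5: conclusion.* On the open set $M_2$ where $A$ has rank three, polar decomposition and the orientation trivialize $\eta$ as $\mathbb R^3\oplus\mathbb R$. They therefore identify $\Lambda^+\eta$ with $\mathbb R^3$.

On the open set $M_1$ where the least singular value of $A$ is simple, its singular direction is a line $\ell\subset\mathbb R^3$. The self-dual part of the bivector of $A(\ell^\perp)$ spans a line in $\Lambda^+\eta$. Hence $\Lambda^+\eta=L\oplus\det L$ there.

These two sets cover $M$. On their intersection the line just constructed is $\ell$ itself. We obtain $g:M\to\mathcal T^+$ with $g^*\xi=\Lambda^+\eta$. Moreover $g^*\zeta=0$, because the map to $\mathbb{RP}^2$ on the intersection extends over $M_1$.

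Thus $g^*\delta^+=3\Lambda^+\eta$. This has a representative of rank four by Step 3, so the claim compresses $g$ into $\mathcal T$. Equation (2) now gives (1). ∎

To use Proposition 7, we replace $\mathbb{RP}^2$ by a manifold with more coverings. Let $E$ be the trefoil exterior and $\mathrm{Mb}$ the Möbius band. Form
$$Y=(\mathrm{Mb}\times S^1)\cup E,$$
identifying $\partial\mathrm{Mb}$ with the longitude and $S^1$ with the meridian. The homology equivalence $E\to D^2\times S^1$ gives a map $Y\to\mathbb{RP}^2\times S^1$. Pull $\mu_0$ back to a bundle $\mu$ on $Y$.

We will use one observation about a closed connected non-orientable surface $R$.

**(S)** *Changing an isomorphism $\nu^e\cong f^*\mu$ changes the induced framing of $TR\oplus\nu^e$ by the reduction modulo two of a class in $H^1(R;\mathbb Z^w)$. Every element of $[R,SO]=H^1(R;\mathbb Z/2)$ occurs in this way.*

The first assertion follows because a full rotation generates $\pi_1(SO)$. The second holds because $H^2(R;\mathbb Z^w)=\mathbb Z$ has no torsion.

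**Lemma 9.** *The manifold $Y$ has the following properties.*

1. *Every manifold with a datum over $\mathbb{RP}^2$ has one over $Y$.*
2. *It embeds in $S^5$ with normal bundle $\mu$.*
3. *For $e=2,3$, the sphere $S^5$ has an integrable datum over $Y$ with non-empty connected submanifold and local degree $e$.*

*Proof.* (1) The map $Y\to\mathbb{RP}^2\times S^1$ is a homology isomorphism for every coefficient system that factors through the orientation character. The systems in the Serre spectral sequence of the root fibration are of this kind. Hence
$$\mathcal T_e(Y)\to\mathcal T_e(\mathbb{RP}^2\times S^1)$$
is a homology equivalence of simply connected spaces, and so a homotopy equivalence. It respects $\delta_e$, and its target contains $\mathcal T_e(\mathbb{RP}^2)$.

(2) Embed $\mathbb{RP}^2\times S^1\subset\mathbb R^4\times S^1\subset S^5$ standardly. The closed manifold $Y_1=E\cup(D^2\times S^1)$ bounds a 4-ball with evenly framed 2-handles attached [Ka]. This handlebody embeds in $\mathbb R^5$, because its double is a connected sum of copies of $S^2\times S^2$. Place it in a ball away from $\mathbb{RP}^2\times S^1$.

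Push the core of $D^2\times S^1\subset Y_1$ into the handlebody, and push $\{\mathrm{pt}\}\times S^1$ off $\mathbb{RP}^2\times S^1$. Both circles are null-homotopic in the complement of the two 3-manifolds. By general position, an embedded annulus joins the original circles with its interior in that complement.

Choose a unit normal field along the annulus that is normal to the 3-manifolds at its ends. Take it normal to the handlebody at one end and constant in the circle direction at the other. Join the 3-manifolds by the boundary of the orthogonal disc bundle.

The result is $Y$: the gluing can vary only by twists along $\partial\mathrm{Mb}$, and these are isotopic to the identity in the Möbius band. The normal bundle is trivialized on $E$ and on the joining piece, and is $\mu_0$ on $\mathrm{Mb}\times S^1$. It is therefore $\mu$.

(3) The manifold $Y$ fibres over $S^1$ with fibre $\Sigma=\mathbb{RP}^2\#T^2$. The sixth power of the monodromy is the twist along $\partial\mathrm{Mb}$, so $\Sigma\times S^1$ covers $Y$. Since $\partial\mathrm{Mb}$ is null-homologous in $\Sigma$, the pullback of $\mu$ comes from a bundle on $\Sigma$ with Euler number $\pm2$.

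Take a connected non-orientable covering $\Sigma_e\to\Sigma$ of degree $2e$. It has $2e+2$ crosscaps. A connected sum of standard projective planes therefore embeds it in $\mathbb R^4$ with normal Euler number $\pm4$, of the required sign. Then
$$Y_e=\Sigma_e\times S^1\subset\mathbb R^4\times S^1\subset S^5$$
covers $Y$, and its normal bundle satisfies $\nu^e\cong f^*\mu$.

Since $\pi_5(BSO)=0$, there are framings completing these choices to a datum. The framing $\varphi$ is a product, because it extends over $\mathbb R^4\times S^1\simeq S^1$. Either framing of the circle factor can be obtained by twisting the embedding of $\mathbb R^4\times S^1$.

The framing pulled back from $Y$ differs from a product by an element of
$$[S^1\wedge(\Sigma_e)_+,SO],$$
a group of order at most four. It becomes a product after composing with a fourfold covering in the circle direction. Match the circle factors by twisting the embedding, and then match the surface factors by (S). The datum is now integrable. ∎

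## 5. Getting the universal submanifold

**Dimensions five, six and seven.** Put $N_0=Y$ for $n=5$. For $n=6,7$ put
$$N_0=Y\times S^{n-5}\subset\mathbb R^5\times S^{n-5}\subset S^n.$$
The data in Lemma 9(3) can be made standard outside a compact subset of $\mathbb R^5$. They, and their products with $S^{n-5}$, supply the hypothesis of Proposition 7.

By Proposition 8 and Lemma 9(1), every closed oriented $n$-manifold has a datum over $N_0$. Proposition 7 turns it into an integrable datum over one fixed $N$. The submanifold $F$ of Proposition 6 is then universal.

**Dimension four.** Here an integrable datum can be written down directly. Let $N\subset S^4$ consist of two copies $\Sigma_\pm$ of $\Sigma$, with normal Euler numbers $\pm2$. Let $M$ have signature $\sigma$.

Choose a connected non-orientable surface $R_+\subset M$ dual to $w_2(M)$. Connected sums with the two standard projective planes change $(R_+^2,\chi(R_+))$ by $(\pm2,-1)$. We can thus arrange
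$$R_+^2=-\chi(R_+)=k$$
with $k$ arbitrarily large.

The congruence $R_+^2+2\chi(R_+)\equiv\sigma\pmod4$ for characteristic surfaces [GM] shows that $k'=k+\sigma$ is divisible by four. Hence a ball disjoint from $R_+$ contains a connected non-orientable surface $R_-$ with
$$R_-^2=\chi(R_-)=-k'.$$
Take a sum of $k'/4+1$ projective planes of Euler number $2$ and $3k'/4+1$ of Euler number $-2$.

Give $R=R_+\cup R_-$ local degree two. Then $\delta(R)$ has the same $w_2$ as $M$, and
$$p_1(\delta(R))=-3(k-k')=3\sigma.$$
These two classes determine stable oriented bundles on $M$, so $TM=\delta(R)$.

The surfaces $R_\pm$ cover $\Sigma_\pm$ with degrees $k$ and $k'$. The Euler numbers give $\nu^2\cong f^*\mu$. By (S), this isomorphism can be chosen to make the datum integrable. Proposition 6 applies.

**Dimensions at least eight.** Suppose that $p:M\to S^n$ is branched over a smooth $F$, and put $R=p^{-1}(F)$. Let $\mu$ and $\nu$ be the normal bundles of $F$ and $R$. We use rational coefficients.

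The square of the twisted Thom class of $F$ maps to $H^4(S^n)=0$. Hence $p_1(\mu)=0$. Since $e^2p_1(\nu)=p^*p_1(\mu)$ and $TM|_R=\nu-p^*\mu$ stably, the class $p_1(M)$ vanishes near $R$. It also vanishes on $M-R$, which immerses in $S^n$. Therefore
$$p_1(M)^2=0.$$
This excludes $\mathbb{CP}^4$ and its products with spheres. Together with the classical cases $n=2,3$, it completes the proof of the theorem. ∎

## 6. Concluding remarks and questions

The branching set can be made exactly the same for all manifolds. Each map $\omega_9$ used above is the restriction of a cyclic covering $S^n\to S^n$. After the changes in Proposition 2, that covering is branched over the entire part of $F$ arising from its wrinkle. The rest of $F$ is branched in a covering $S^n\to S^n$ obtained from a datum that covers every component of $N$. Such data were constructed above.

Add to $F$ an unknotted sphere in a separate ball. Simple branching over this sphere realizes connected sums of coverings. Summing any of our coverings with the finitely many coverings just described leaves its total space unchanged and makes every component branched.

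Two features of the construction are necessary. If $F$ is orientable, its normal Euler class vanishes, and so $p_1(M)$ is torsion. Thus a universal submanifold must be non-orientable when $n\ge4$.

If all local degrees are at most two, the formula for $p_1(\delta_2)$ makes $p_1(M)$ divisible by three modulo torsion. The manifolds $\mathbb{CP}^3$ and $\mathbb{CP}^3\times S^1$ therefore show that the bound on local degrees is sharp in dimensions six and seven.

Our use of compactness gives no picture of $F$ and no useful bound on its number of components.

**Question 1.** Is there a connected universal submanifold in $S^5$, $S^6$ or $S^7$?

For $n\ge8$, the obstruction in Section 5 already prevents some manifolds from having any smooth branching set. This leaves a relative form of the problem, which we have not settled.

**Question 2.** For $n\ge8$, does one submanifold of $S^n$ serve for all manifolds that admit some smooth branching set?

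## References

[A] J. W. Alexander, *Note on Riemann spaces*, Bull. Amer. Math. Soc. 26 (1920), 370–372.

[BE] I. Berstein and A. L. Edmonds, *The degree and branch set of a branched covering*, Invent. Math. 45 (1978), 213–220.

[B] N. Brand, *Necessary conditions for the existence of branched coverings*, Invent. Math. 54 (1979), 1–10.

[CE] R. Casals and J. B. Etnyre, *Transverse universal links*, arXiv:1712.09968.

[CMP] D. Cooper, L. Mavrakis and P. Patel, *Combinatorial characterizations and branched manifolds*, arXiv:2510.06514.

[CT] D. Cooper and W. P. Thurston, *Triangulating 3-manifolds using 5 vertex link types*, Topology 27 (1988), 23–25.

[D] J. L. Dupont, *K-theory obstructions to the existence of vector fields*, Acta Math. 133 (1974), 67–80.

[EM] Y. Eliashberg and N. Mishachev, *Wrinkling of smooth mappings and its applications, I*, Invent. Math. 130 (1997), 345–369.

[G] A. Gaifullin, *Universal realisators for homology classes*, Geom. Topol. 17 (2013), 1745–1772.

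[GGRR] F. González-Acuña, A. Guzmán-Tristán, J. Rodríguez-Viorato and J. A. Rodríguez Migueles, *On the existence of universal links in three-manifolds*, arXiv:2511.14985.

[GM] L. Guillou and A. Marin, *Une extension d'un théorème de Rohlin sur la signature*, C. R. Acad. Sci. Paris 285 (1977), 95–98.

[HQ] A. Hatcher and F. Quinn, *Bordism invariants of intersections of submanifolds*, Trans. Amer. Math. Soc. 200 (1974), 327–344.

[HLM] H. M. Hilden, M. T. Lozano and J. M. Montesinos, *On knots that are universal*, Topology 24 (1985), 499–504.

[H] M. W. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959), 242–276.

[IP] M. Iori and R. Piergallini, *4-manifolds as covers of the 4-sphere branched over non-singular surfaces*, Geom. Topol. 6 (2002), 393–401.

[Ka] S. J. Kaplan, *Constructing framed 4-manifolds with given almost framed boundaries*, Trans. Amer. Math. Soc. 254 (1979), 237–263.

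[Ko] U. Koschorke, *Vector fields and other vector bundle morphisms: a singularity approach*, Lecture Notes in Math. 847, Springer, 1981.

[Ku] N. H. Kuiper, *The quotient space of CP(2) by complex conjugation is the 4-sphere*, Math. Ann. 208 (1974), 175–177.

[LS] Y. Liu and H. Sun, *Virtual 1-domination of 3-manifolds*, Compos. Math. 154 (2018), 621–639.

[PZ] R. Piergallini and D. Zuddas, *A universal ribbon surface in $B^4$*, arXiv:math/0308222.

[T] W. P. Thurston, *Universal links*, preprint, 1982.
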